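# On compact relaxations for mixed-integer sets generated by monotone dynamic programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we ask how closely the convex hull of a mixed-integer set can be approximated by one small convex program that does not depend on the objective. We consider sets generated by a dynamic program with polynomially many discrete states and one integer state of exponential range. The integer state may be updated by arbitrary monotone functions, given as Boolean circuits. For every such program of size $N$, we construct a semidefinite relaxation of size $(N/\epsilon)^{O(1)}$ and a linear relaxation of size $(N/\epsilon)^{O(\log N/\log\log N)}$. Both attain a $1-\epsilon$ fraction of the minimum cost for all nonnegative cost vectors simultaneously. The result applies to the set $\{(w,x)\in\mathbb R\times\mathbb Z^n: w\le f(a^\top x),\ 0\le x\le\mu\}$ with $f$ monotone, where it approximately implies every valid inequality. It also applies to resource-constrained paths, lot-sizing with arbitrary capacities, and fixed-charge flows in series-parallel networks. Finally, we show that linear relaxations need exponential size if a second integer state is allowed or the circuits are unrestricted.

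**Mathematics Subject Classification:** 90C11 · 90C22 · 90C39 · 90C57

## 1 Introduction

Our starting point is the mixed-integer nonlinear set

$$\mathcal X=\{(w,x)\in\mathbb R\times\mathbb Z^n:\ w\le f(a^\top x),\ 0\le x\le \mu\}.$$

For concave $f$, Li, Wang, Chen and Dai [18] derive facets of $\operatorname{conv}(\mathcal X)$ by lifting, building on work on submodular sets [1, 23] and mixed-integer knapsack sets [3]. Such results give no bound on the strength of the facets that remain unknown. A short complete description is impossible, because knapsack polytopes occur as faces, and these can require linear extended formulations of size $2^{\Omega(\sqrt n)}$ [22]. In the original variables, even a close approximation requires superpolynomially many inequalities [10].

One can still hope for a small extended formulation that nearly implies all valid inequalities. We construct one for a class of sets that extends well beyond $\mathcal X$.

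A *monotone program* $\mathcal D$ consists of the following data:

- an ordered finite set $V$ of *nodes*, the last of which is the *root*;
- a finite set $E$ of *arcs*, where arc $e$ has a *head* $v_{e0}$ and $d_e\in\{0,1,2\}$ *tails* $v_{e1},\dots,v_{ed_e}$ that precede the head;
- a set of *loads* $\mathcal L=\{0,\dots,2^B-1\}$ and a *budget* $b\in\mathcal L$;
- for each arc $e$, a nondecreasing function $\varphi_e:\mathcal L^{d_e}\to\mathcal L$, given by a Boolean circuit of fan-in two (a constant if $d_e=0$).

A *plan* for a node $v$ consists of an arc $e$ with head $v$ and a plan for each tail of $e$. Its load is $\varphi_e$ applied to the loads of these subplans. Its incidence vector $y\in\mathbb Z_+^E$ counts how often each arc is used. A plan for the root is *feasible* if its load is at most $b$. We write $P(\mathcal D)$ for the convex hull of the incidence vectors of feasible plans.

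Throughout, we assume that a feasible plan exists, and we delete nodes that have no plan. We let $S\ge16$ bound $B$ and the circuit sizes. We let $N\ge S$ bound $|V|$, $|E|$, and the number of arcs in any plan, counted with multiplicity.

With additive loads, this model describes an arbitrary polynomial-size dynamic program with one added knapsack constraint. Examples are the multiple-choice knapsack, tree knapsack and constrained path problems. Other load functions express time windows, inventories and flow capacities.

Problems of this kind have long been known to admit fully polynomial-time approximation schemes [12, 24, 26]. These schemes round the objective, so they do not yield one relaxation for all objectives. Nor does an efficient algorithm imply a small linear relaxation in general, as the matching polytope shows [7]. The flow formulation of Martin, Rardin and Campbell [20] is exact, but it needs a node for every load. Rounding the loads does not help, since a plan of load $b+1$ may cost nothing while every feasible plan is expensive.

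The closest published results concern a single constraint. Van Vyve and Wolsey [25] asked for a polyhedral counterpart of the knapsack approximation scheme. For the maximum knapsack problem, gap $1+\epsilon$ is attained at size $n^{O(1/\epsilon)}$ by Bienstock's linear formulation [5] and by the Lasserre hierarchy [17]. For the minimum knapsack problem, Bazzi, Fiorini, Huang and Svensson [4] obtain gap $2+\epsilon$ at size $(1/\epsilon)^{O(1)}n^{O(\log n)}$, and they extend their method to flow cover inequalities; see also [11]. For capacitated lot-sizing, Carnes and Shmoys [8] obtain gap $2$ with exponentially many inequalities. We know of no earlier relaxation of subexponential size and bounded gap for general monotone programs.

### 1.1 Main contributions

A *formulation* of a set $Q$ is a linear or semidefinite system whose feasible region projects onto $Q$. Its *size* is the number of inequalities in the linear case, and the total order of the semidefinite blocks in the semidefinite case.

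**Theorem 1.1.** *Let $\mathcal D$ be a monotone program and $0<\epsilon\le 1/2$. There are a semidefinite formulation of size $(N/\epsilon)^{O(1)}$ and a linear formulation of size $(N/\epsilon)^{O(\log S/\log\log S)}$, each of which defines a set $Q$ with $P(\mathcal D)\subseteq Q\subseteq\mathbb R^E_+$ such that*

*(i) $c^\top y\ge(1-\epsilon)\min\{c^\top y':y'\in P(\mathcal D)\}$ for all $y\in Q$ and all $c\in\mathbb R^E_+$;*

*(ii) every point of $Q$ is within $\ell_1$-distance $\epsilon$ of $P(\mathcal D)$.*

*Each formulation can be written down deterministically in time polynomial in its size bound.*

If every arc occurs in a feasible plan, then (ii) also gives gap $1+\epsilon$ for maximizing any $c\ge0$. We complement the theorem as follows.

- For $\mathcal X$ with $f$ monotone, we obtain one relaxation that implies every valid inequality up to an error that is small relative to its coefficients (Theorem 5.1).
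- We obtain guarantee (i), in the natural variables, for resource-constrained paths, capacitated lot-sizing and series-parallel fixed-charge flows (Theorem 5.4).
- We show that neither the single load nor the bound on the circuits can be dropped from the linear statement (Propositions 5.5 and 5.6).

The formulation does not balance flow at every load. It balances only hash values of the binary prefixes of the loads. The difficulty is that a fractional solution may behave differently for different hash functions. The hash functions must therefore be chosen so that the relaxation itself can prove that collisions are rare.

Several ingredients come from other fields. Hashing of dyadic intervals is standard in data streams [9]. Section 3.1 adapts the sum-check argument [19], and Section 3.2 uses error reduction by expander walks [2, 21]. Lemma 4.3 follows the central idea of the no-signaling proofs of Kalai, Raz and Rothblum [16], in which an algebraic encoding keeps errors from doubling at each step of a computation. Kalai, Raz and Regev [15] used those proofs to show hardness results for linear programming. To our knowledge, their use for approximating integer hulls is new, as is the polynomial-size semidefinite version.

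### 1.2 Outline

Section 2 introduces flow equations and certificates of nonnegativity. Section 3 constructs the hash functions. Section 4 gives the formulation and proves Theorem 1.1. Section 5 contains the applications and the lower bounds, and Section 6 concludes.

## 2 Preliminaries

In this section, we collect two elementary tools. We write $[m]=\{1,\dots,m\}$, and $\mathbf 1\{\cdot\}$ for the indicator of an event.

### 2.1 The flow equations

The incidence vector of every plan for the root satisfies

$$\sum_{e:\,v_{e0}=\mathrm{root}}y_e=1,\qquad \sum_{e:\,v_{e0}=v}y_e=\sum_{e,\,k\ge1:\,v_{ek}=v}y_e\quad(v\ne\mathrm{root}).\tag{1}$$

**Lemma 2.1.** *For every $c\in\mathbb R^E$ there are $\bar c\in\mathbb R_+^E$ and $p\in\mathbb R$ with $|p|\le N\|c\|_\infty$ such that $\bar c^\top y=c^\top y-p$ for all solutions $y$ of (1). Moreover, every nonnegative solution of (1) has $\sum_e y_e\le N$.*

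*Proof.* Let $p_v$ be the least cost of a plan for $v$, regardless of its load. Put $\bar c_e=c_e+\sum_{k\ge1}p_{v_{ek}}-p_{v_{e0}}\ge0$ and $p=p_{\mathrm{root}}$. The identity follows from (1). For the last claim, take $c_e=-1$ for all $e$ and use $\bar c^\top y\ge0$. ∎

### 2.2 Certificates and pseudo-measures

A *view* on $\mathbb F_2^m$ is a linear map $A:\mathbb F_2^m\to\mathbb F_2^r$, and its size is $2^r$. For a finite family $\mathcal V$ of views, with repetitions allowed, let $\|\mathcal V\|$ be the sum of their sizes. Let $\mathcal V^t$ be the family of all maps $z\mapsto(A_1z,\dots,A_tz)$ with $A_1,\dots,A_t\in\mathcal V$. Then $\|\mathcal V^t\|=\|\mathcal V\|^t$.

A real function of $z\in\mathbb F_2^m$ is *$\mathcal V$-local* if it depends only on $Az$ for some $A\in\mathcal V$. We use two cones of nonnegative functions:

- $\mathcal C_{\rm LP}(\mathcal V)$ consists of the sums of nonnegative $\mathcal V$-local functions;
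- $\mathcal C_{\rm SDP}(\mathcal V)$ consists of the sums of squares of linear combinations of $\mathcal V$-local functions.

Taking square roots shows that $\mathcal C_{\rm LP}(\mathcal V)\subseteq\mathcal C_{\rm SDP}(\mathcal V)$. We write $\mathcal C(\mathcal V)$ in statements that apply to either cone. Both cones are invariant under translations $z\mapsto z+u$. This invariance is what allows one formulation to serve all objectives.

A *pseudo-measure* for $\mathcal V$ is a linear functional $\Lambda$ on the span of $\mathcal C(\mathcal V)$ that is nonnegative on $\mathcal C(\mathcal V)$. Any sum of point evaluations is an example. For an event $\mathcal E$, we abbreviate $\Lambda(\mathbf 1\{\mathcal E\})$ to $\Lambda[\mathcal E]$. Pseudo-measures are sparse versions of the Sherali–Adams and Lasserre relaxations.

**Lemma 2.2.** *The pseudo-measures for $\mathcal V$ have a formulation of size at most $\|\mathcal V\|$. It is linear for $\mathcal C_{\rm LP}$ and semidefinite for $\mathcal C_{\rm SDP}$, and it can be written down in time polynomial in $m$ and $\|\mathcal V\|$.*

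*Proof.* Let $\chi_\alpha(z)=(-1)^{\alpha^\top z}$. The functions of $Az$ are spanned by the $\chi_\alpha$ with $\alpha$ in the row space of $A$. Let $\mathcal R$ be the union of these row spaces over $A\in\mathcal V$, so that $|\mathcal R|\le\|\mathcal V\|$. The characters are linearly independent, so we may use the numbers $\Lambda(\chi_\alpha)$ as variables.

In the linear case, the constraints are $\Lambda[Az=\beta]\ge0$ for all $A\in\mathcal V$ and all $\beta$. In the semidefinite case, the constraint is $(\Lambda(\chi_{\alpha+\alpha'}))_{\alpha,\alpha'\in\mathcal R}\succeq0$. ∎

## 3 Equality tests with small certificates

In this section, we construct linear hash functions whose collision bound can be certified in the cones above. In real expressions, a bit $z_i$ is read as $0$ or $1$.

A *$\delta$-test* on $\mathbb F_2^m$ is a pair of families of views $\mathcal H\subseteq\mathcal V$ such that

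$$\delta-z_i\Pr_{H\in\mathcal H}[Hz=0]\ \in\ \mathcal C(\mathcal V)\qquad\text{for all }i\in[m],\tag{2}$$

where $H$ is uniform in $\mathcal H$. We call the test *linear* or *semidefinite* according to the cone.

**Theorem 3.1.** *Let $m\ge16$ and $0<\delta\le1/2$. There is a linear $\delta$-test with $\|\mathcal V\|\le(m/\delta)^{O(\log m/\log\log m)}$, and there is a semidefinite $\delta$-test with $\|\mathcal V\|\le(m/\delta)^{O(1)}$. Both can be constructed in time polynomial in these bounds.*

We prove the two statements in turn. Put $\kappa=\lceil\sqrt{\log_2m}\,\rceil$ and $h=\lceil\log_\kappa m\rceil$. Then $\kappa\ge2$, $h\le\kappa^2$ and $h+\kappa=O(\log m/\log\log m)$.

### 3.1 A linear test

**Lemma 3.2.** *Let $q$ be a power of two. There is a linear $(h\kappa/q)$-test $(\mathcal H_0,\mathcal V_0)$ in which $\mathcal H_0$ consists of $q^h$ views with values in $\mathbb F_q$, and $\|\mathcal V_0\|\le m^{O(1)}q^{h+\kappa}$. The family $\mathcal V_0$ contains the view $(z_i,Hz)$ for all $i\in[m]$ and $H\in\mathcal H_0$.*

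*Proof.* Label $m$ leaves of a complete $\kappa$-ary tree of height $h$ with the bits of $z$, regarded as elements of $\mathbb F_q$. Label the other leaves with $0$. Given $r\in\mathbb F_q^h$, a vertex at height $l$ whose children have labels $\lambda_0,\dots,\lambda_{\kappa-1}$ receives the label

$$\lambda_0+\lambda_1r_l+\dots+\lambda_{\kappa-1}r_l^{\kappa-1}.$$

A label at height $l$ is $\mathbb F_2$-linear in $z$ and involves only $r_1,\dots,r_l$. Let $H_rz$ be the label at height $h$, and let $\mathcal H_0=\{H_r:r\in\mathbb F_q^h\}$.

Fix $i$. Let $L_l$ be the label of the ancestor of leaf $i$ at height $l$, and put $\psi_l(z)=z_i\Pr_r[L_l=0]$. Since $L_0=z_i$, we have $\psi_0=0$. For fixed $r_1,\dots,r_{l-1}$, consider

$$z_i\mathbf 1\{L_{l-1}=0\}+\frac{\kappa}{q}-z_i\Pr_{r_l}[L_l=0].\tag{3}$$

This function depends only on $z_i$ and the labels of the $\kappa$ children of that ancestor. These form a view of size $2q^\kappa$.

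The function (3) is nonnegative. This is clear if $L_{l-1}=0$. Otherwise $L_l$ is a nonzero polynomial in $r_l$ of degree less than $\kappa$, so it has fewer than $\kappa$ roots.

Let $\mathcal V_0$ consist of all these views, the views $(z_i,H_rz)$, and $\mathcal H_0$. Averaging (3) gives $\psi_{l-1}+\kappa/q-\psi_l\in\mathcal C_{\rm LP}(\mathcal V_0)$. Summing over $l\in[h]$ gives $h\kappa/q-\psi_h\in\mathcal C_{\rm LP}(\mathcal V_0)$, as required. ∎

Taking the least power of two $q\ge h\kappa/\delta$ proves the linear statement of Theorem 3.1.

### 3.2 A semidefinite test

For constant $\delta$, Lemma 3.2 already gives polynomial size. We first shorten the hash values, and then reduce the error.

**Lemma 3.3.** *There is a linear $\frac14$-test $(\mathcal G,\mathcal V_1)$ with $\|\mathcal V_1\|\le m^{O(1)}$ such that every view in $\mathcal G$ has three output bits and $|\mathcal G|$ is a perfect square. Each bit $z_i$ is $\mathcal V_1$-local.*

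*Proof.* Apply Lemma 3.2 with $8h\kappa\le q<16h\kappa$. Then $q\le\kappa^7$, so $q^h\le(\kappa m)^7$ and $q^\kappa\le 2^{7\kappa^2}=m^{O(1)}$.

Let $\mathcal G$ consist of all maps $MH$, where $H\in\mathcal H_0$ and $M:\mathbb F_q\to\mathbb F_2^3$ is $\mathbb F_2$-linear. For each $H$, the function

$$z_i\mathbf 1\{Hz=0\}+\tfrac18-z_i\Pr_M[MHz=0]$$

is nonnegative and $\mathcal V_0$-local. Average it over $H$ and add the certificate of Lemma 3.2. This proves (2) with $\delta=1/4$ and $\mathcal V_1=\mathcal V_0\cup\mathcal G$. Finally, $|\mathcal G|$ is a power of two, and we list each view twice if it is not a square. ∎

We use the following expanders [13, Theorem 8.2]. For every $s$ there is an explicit $8$-regular multigraph on $s^2$ vertices whose nontrivial eigenvalues have absolute value at most $5\sqrt2$.

Take the sixth power of such a graph on the vertex set $\mathcal G$. It has constant degree. Its symmetric transition matrix $T$ satisfies $\|T-J\|\le1/2$ in operator norm, where $J$ is the matrix with all entries $1/|\mathcal G|$.

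*Proof of the semidefinite statement of Theorem 3.1.* Let $t=\lceil\log_2(1/\delta)\rceil$. For every walk $G_1,\dots,G_{2t-1}$ in this graph, put the view $(G_1z,\dots,G_{2t-1}z)$ into $\mathcal H$. Then $\|\mathcal H\|\le|\mathcal G|\,2^{O(t)}$. Let

$$\mathcal V=\mathcal H\cup(\mathcal V_1\cup\mathcal H)^3,$$

so that $\|\mathcal V\|\le(m/\delta)^{O(1)}$.

For a vector $g$ indexed by $\mathcal G$, let $\bar g$ be the mean of its entries and $|g|^2$ the mean of their squares. Let $D=D(z)$ be the diagonal matrix with entries $\mathbf 1\{Gz=0\}$, and let $p(z)=\Pr_{G\in\mathcal G}[Gz=0]$.

Fix $i$, and define vectors of functions of $z$ by

$$g_0=z_i\mathbf e,\qquad g_{l+1}=DTg_l,$$

where $\mathbf e$ is the all-ones vector. Each entry of $g_l$ is a linear combination of functions $z_i\mathbf 1\{G_1z=\dots=G_lz=0\}$, where $G_1,\dots,G_l$ is a walk. Since $D^2=D$ and $T\mathbf e=\mathbf e$,

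$$|g_t|^2=\frac{z_i}{|\mathcal G|}\,\mathbf e^\top D(TD)^{2t-2}\mathbf e=z_i\Pr_{H\in\mathcal H}[Hz=0].\tag{4}$$

Let $0\le l<t$, and write $g=g_l$ and $g'=(T-J)g$. Then $g_{l+1}=DJg+Dg'$. As $g=z_ig$, we also have $|DJg|^2=z_i\,p\,\bar g^2$. The parallelogram law gives

$$
\begin{aligned}
\tfrac12|g_l|^2-|g_{l+1}|^2
={}&|DJg-Dg'|^2+2|(I-D)g'|^2\\
&+2\left(\tfrac14-z_ip\right)\bar g^2
+\left(\tfrac12|g|^2-\tfrac12\bar g^2-2|g'|^2\right).
\end{aligned}\tag{5}
$$

Each term on the right belongs to $\mathcal C_{\rm SDP}(\mathcal V)$:

- The first two terms are sums of squares. Each squared function is a linear combination of functions that depend on $z_i$, one view in $\mathcal G$ and one walk. Such functions are $\mathcal V$-local.
- By Lemma 3.3, $\frac14-z_ip$ is a sum of nonnegative $\mathcal V_1$-local functions $\psi$. Hence the third term is twice the sum of the squares $(\sqrt\psi\,\bar g)^2$.
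- The last term is a quadratic form with constant coefficients in the entries of $g$. It is positive semidefinite, because $|(T-J)g|^2\le\frac14(|g|^2-\bar g^2)$ for every real vector $g$.

Multiply (5) by $2^{-(t-1-l)}$ and sum over $l$. This shows that $2^{-t}z_i-|g_t|^2\in\mathcal C_{\rm SDP}(\mathcal V)$. Adding the nonnegative local function $\delta-2^{-t}z_i$ and using (4) proves (2). ∎

## 4 Compact relaxations for $P(\mathcal D)$

In this section, we turn a $\delta$-test into a relaxation of $P(\mathcal D)$. The argument is the same for both cones. The value of $\delta$ is chosen in Section 4.3.

### 4.1 The formulation

Write loads with $B$ bits, most significant first. A *dyadic interval of level $j$* is the set of loads that have a given prefix of length $j$. A *box* for arc $e$ is a tuple $\mathbf I=(I_0,\dots,I_{d_e})$ of dyadic intervals. It is *admissible* if

$$\varphi_e(\min I_1,\dots,\min I_{d_e})\le\max I_0$$

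and, when the head of $e$ is the root, the left-hand side is also at most $b$.

For each tuple of levels $\mathbf j\in\{0,\dots,B\}^{d_e+1}$, fix a circuit $C_{e,\mathbf j}$ that reads the first $j_k$ bits of a load $\ell_k$, for $k=0,\dots,d_e$. It outputs $1$ exactly when these prefixes define an admissible box. Each gate is a constant, a copy of an input bit, or a function of two earlier gates. The last gate is the output. After padding, all these circuits have the same number $m$ of gates, with $S\le m=O(S)$.

A *record* for $e$ is an arbitrary bit string $Z$ with one position for each bit of $\ell_0,\dots,\ell_{d_e}$ and one for each gate of each circuit $C_{e,\mathbf j}$. A gate is *faulty* in $Z$ if its bit differs from the value computed from the bits of $Z$ that it reads. An output gate is also faulty if its bit is $0$.

A *word* is a string of one of the following two kinds, padded with zeros to length $m$:

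- the first $j$ bits of some $\ell_k$, denoted $\ell_k|j$, where $0\le j\le B$;
- the bits of the first $t$ gates of some $C_{e,\mathbf j}$, where $0\le t\le m$.

Every word is a linear function $\Pi Z$ of the record. Fix a $\delta$-test $(\mathcal H,\mathcal V)$ on $\mathbb F_2^m$. Let $\mathcal V_e$ consist of the single bits of $Z$ and the views $A\Pi$, where $A\in\mathcal V$ and $\Pi$ is a word.

The variables of the formulation are $y\in\mathbb R^E$ and, for each arc $e$, a pseudo-measure $\Lambda_e$ for $\mathcal V_e^8$. The constraints are (1) and

$$\Lambda_e(1)=y_e,\qquad \Lambda_e[\text{gate }\gamma\text{ is faulty}]=0\quad\text{for all }e\text{ and }\gamma,\tag{6}$$

$$\sum_{e:\,v_{e0}=v}\Lambda_e\big[H(\ell_0|j)=\beta\big]=\sum_{e,\,k\ge1:\,v_{ek}=v}\Lambda_e\big[H(\ell_k|j)=\beta\big].\tag{7}$$

Equation (7) is imposed for every node $v$ other than the root, every $0\le j\le B$, every $H\in\mathcal H$ and every value $\beta$.

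Let $Q$ be the projection onto $y$. It is convex and contained in $\mathbb R_+^E$. There are $S^{O(1)}$ words per arc. By Lemma 2.2, the formulation has size $(N\|\mathcal V\|)^{O(1)}$ and can be written down in time of the same form.

**Lemma 4.1.** $P(\mathcal D)\subseteq Q$.

*Proof.* Take a feasible plan. Each occurrence of an arc $e$ has loads $\ell_1,\dots,\ell_{d_e}$ at its tails and $\ell_0=\varphi_e(\ell_1,\dots,\ell_{d_e})$ at its head. By monotonicity, every box that contains these loads is admissible. Evaluating the circuits correctly therefore gives a record with no faulty gate.

Let $\Lambda_e$ be the sum of the point evaluations at these records, over all occurrences of $e$. Then (1) and (6) hold. Each subplan for $v$ contributes its load once to each side of (7), so (7) holds as well. ∎

### 4.2 Two properties of feasible solutions

Fix a feasible solution and an arc $e$. Consider an event $\mathcal E$ that depends on $H\in\mathcal H$ and that, for each $H$, is determined by at most eight views in $\mathcal V_e$. Define

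$$\langle\mathcal E\rangle=\mathbb E_{H\in\mathcal H}\,\Lambda_e[\mathcal E]\ \ge0.$$

A pointwise linear inequality between indicators remains true after applying $\langle\cdot\rangle$, provided that it involves at most eight views in total for each $H$. Commas between events denote conjunction.

For a word $\Pi$ and a string $u\in\mathbb F_2^m$, let $\Pi\sim u$ denote the event $H\Pi Z=Hu$. Substituting $z=\Pi Z+u$ in (2) gives a function in $\mathcal C(\mathcal V_e)$. Applying $\Lambda_e$ to it yields

$$\big\langle\,\Pi\sim u,\ (\Pi Z)_i\ne u_i\,\big\rangle\le\delta y_e\qquad\text{for all }\Pi,\ u,\ i.\tag{8}$$

We call the event in (8) a *collision*. For a dyadic interval $I$ of level $j$ with padded prefix $u$, we write $\ell_k\sim I$ for the event $(\ell_k|j)\sim u$. The event $\ell_k\sim\mathcal L$ always holds.

The first lemma shows that these events are almost additive.

**Lemma 4.2.** *Let $\mathcal I$ be a partition of $\mathcal L$ into at most $R$ dyadic intervals. Let $\mathcal E$ be a conjunction of at most two events of the form $\ell_{k'}\sim I'$. Then, for each $k$,*

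$$0\le\sum_{I\in\mathcal I}\langle\mathcal E,\ \ell_k\sim I\rangle-\langle\mathcal E\rangle\le2R\delta y_e.$$

*Proof.* Let $I$ have level $j<B$. Let $I^0$ and $I^1$ be its lower and upper halves, and let $\zeta$ be bit $j+1$ of $\ell_k$. Since $H$ is linear, $\ell_k\sim I$ holds if and only if $\ell_k\sim I^{\zeta}$ holds. Hence

$$\mathbf 1\{\ell_k\sim I^0\}+\mathbf 1\{\ell_k\sim I^1\}-\mathbf 1\{\ell_k\sim I\}
=\mathbf 1\{\ell_k\sim I^0,\zeta=1\}+\mathbf 1\{\ell_k\sim I^1,\zeta=0\}.$$

Both events on the right are collisions. Multiplying by $\mathbf 1\{\mathcal E\}$ gives an identity in at most five views. By (8), replacing $I$ by its halves increases $\sum_I\langle\mathcal E,\ell_k\sim I\rangle$ by an amount between $0$ and $2\delta y_e$. The partition $\mathcal I$ arises from $\{\mathcal L\}$ by fewer than $R$ such replacements. ∎

The second lemma shows that the formulation nearly excludes each of the possibly exponentially many inadmissible boxes.

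**Lemma 4.3.** *If the box $\mathbf I$ is not admissible, then*

$$\langle\ell_0\sim I_0,\dots,\ell_{d_e}\sim I_{d_e}\rangle\le(2m+1)\delta y_e.$$

*Proof.* Let $\mathcal B$ be the event on the left, and let $\mathbf j$ be the tuple of levels of $\mathbf I$. Let $u_1,\dots,u_m$ be the correct gate values of $C_{e,\mathbf j}$ on the prefixes that define $\mathbf I$. Thus $u_m=0$. Let $z_1,\dots,z_m$ be the bits of the record for the same gates. Let $\mathcal A_t$ be the event

$$(z_1,\dots,z_t,0,\dots,0)\sim(u_1,\dots,u_t,0,\dots,0).$$

The event $\mathcal A_0$ always holds.

Suppose that $\mathcal B$ and $\mathcal A_{t-1}$ hold and $\mathcal A_t$ fails. By linearity of $H$, we have $z_t\ne u_t$. Then either gate $t$ is faulty, or one of the following cases occurs.

(i) Gate $t$ copies one of the first $j_k$ bits of $\ell_k$, and this bit differs from the corresponding bit of the prefix of $I_k$. Together with $\ell_k\sim I_k$, this is a collision.

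(ii) Gate $t$ reads an earlier gate $s$ with $z_s\ne u_s$. Together with $\mathcal A_{t-1}$, this is a collision.

Thus $\mathbf 1\{\mathcal B,\mathcal A_{t-1}\}-\mathbf 1\{\mathcal B,\mathcal A_t\}$ is at most the indicator that gate $t$ is faulty plus the indicators of at most two collisions. This inequality involves at most eight views: three for $\mathcal B$, two for $\mathcal A_{t-1}$ and $\mathcal A_t$, and three single bits. By (6) and (8),

$$\langle\mathcal B,\mathcal A_{t-1}\rangle-\langle\mathcal B,\mathcal A_t\rangle\le2\delta y_e.\tag{9}$$

If $\mathcal A_m$ holds, then either the output gate is faulty, or $z_m=1\ne u_m$ and we have a collision. Hence $\langle\mathcal B,\mathcal A_m\rangle\le\delta y_e$. Adding (9) for $t\in[m]$ completes the proof. ∎

### 4.3 Proof of Theorem 1.1

Set

$$\Delta=\lceil2N/\epsilon\rceil,\qquad R=2B(\Delta+1),\qquad\delta=\frac1{N\Delta R^3(2m+15)}.$$

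Since $1/\delta=(N/\epsilon)^{O(1)}$ and $m=O(S)$, Theorem 3.1 gives the stated sizes and construction times. Lemma 4.1 gives $P(\mathcal D)\subseteq Q$.

We first prove (i). Let $c\ge0$. If the minimum cost of a feasible plan is $0$, there is nothing to prove. Otherwise, scale $c$ so that this minimum is $\Delta+N$, and put $c'_e=\min\{\Delta,\lfloor c_e\rfloor\}$. A plan has at most $N$ arcs, so every feasible plan has $c'$-cost at least $\Delta$.

For a node $v$ other than the root, let $F_v(\ell)$ be the smaller of $\Delta$ and the least $c'$-cost of a plan for $v$ with load at most $\ell$. If there is no such plan, let $F_v(\ell)=\Delta$. Put $F_{\rm root}\equiv\Delta$.

Each $F_v$ is nonincreasing with values in $\{0,\dots,\Delta\}$. Every interval of $\mathcal L$ is a disjoint union of at most $2B$ dyadic intervals. Hence $\mathcal L$ has a partition $\mathcal I_v$ into at most $R$ dyadic intervals on which $F_v$ is constant. We take $\mathcal I_{\rm root}=\{\mathcal L\}$. These partitions depend on $c$, but they are used only in the analysis.

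Fix an arc $e$, and consider the boxes $\mathbf I$ with $I_k\in\mathcal I_{v_{ek}}$ for all $k$. Every admissible one satisfies

$$F_{v_{e0}}(I_0)\le c'_e+\sum_{k\ge1}F_{v_{ek}}(I_k).\tag{10}$$

This is clear if some term of the sum equals $\Delta$. Otherwise, each tail has a plan of cost $F_{v_{ek}}(I_k)$ and load at most $\min I_k$. Joining these plans by $e$ gives a plan of load at most $\max I_0$, which is feasible if the head is the root. This proves (10).

Now fix a feasible solution of the formulation. Define

$$\nu(\mathbf I)=\langle\ell_0\sim I_0,\dots,\ell_{d_e}\sim I_{d_e}\rangle,\qquad
\Phi_{ek}=\sum_{I\in\mathcal I_{v_{ek}}}F_{v_{ek}}(I)\,\langle\ell_k\sim I\rangle.$$

Using Lemma 4.2 to sum out the other coordinates, of which there are at most two, we obtain

$$0\le\sum_{\mathbf I:\,I_k=I}\nu(\mathbf I)-\langle\ell_k\sim I\rangle\le(2R^2+2R)\delta y_e\le4R^2\delta y_e.\tag{11}$$

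One more application gives

$$\sum_{\mathbf I}\nu(\mathbf I)\le y_e+6R^3\delta y_e.\tag{12}$$

There are at most $R^3$ boxes, and an inadmissible box violates (10) by at most $\Delta$. Therefore

$$
\begin{aligned}
\Phi_{e0}&\overset{(a)}{\le}\sum_{\mathbf I}\nu(\mathbf I)F_{v_{e0}}(I_0)\\
&\overset{(b)}{\le}\sum_{\mathbf I}\nu(\mathbf I)\Big(c'_e+\sum_{k\ge1}F_{v_{ek}}(I_k)\Big)+(2m+1)\Delta R^3\delta y_e\\
&\overset{(c)}{\le}c'_ey_e+\sum_{k\ge1}\Phi_{ek}+(2m+15)\Delta R^3\delta y_e.
\end{aligned}
$$

Here (a) follows from (11), (b) from (10) and Lemma 4.3, and (c) from (11), (12) and $c'_e\le\Delta$. By the choice of $\delta$,

$$\Phi_{e0}-\sum_{k\ge1}\Phi_{ek}\le c'_ey_e+y_e/N.$$

Sum this inequality over all arcs. By (7), the terms on the left that belong to any node other than the root cancel. By (1), the root contributes $\Delta$. Lemma 2.1 gives $\sum_ey_e\le N$, and so

$$c^\top y\ge c'^\top y\ge\Delta-1\ge(1-\epsilon)(\Delta+N).$$

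This proves (i).

To obtain (ii) as well, run the construction with $\epsilon/(2N)$ in place of $\epsilon$. Let $\|c\|_\infty\le1$, and take $\bar c$ from Lemma 2.1. The minimum of $\bar c$ over $P(\mathcal D)$ is at most $2N$. Applying (i) to $\bar c$ gives

$$c^\top y\ge\min\{c^\top y':y'\in P(\mathcal D)\}-\epsilon\qquad\text{for all }y\in Q.$$

Since this holds for every such $c$, the separation theorem gives (ii). ∎

## 5 Applications

In this section, we apply Theorem 1.1 to $\mathcal X$ and to three classical sets, and then examine its assumptions. Here $N\ge16$ bounds the size of the instance. We say that a set has *compact relaxations* with a given property if it is contained in two sets with that property: one with a semidefinite formulation of size $(N/\epsilon)^{O(1)}$, and one with a linear formulation of size $(N/\epsilon)^{O(\log N/\log\log N)}$.

The programs in Sections 5.1 and 5.2 have $(N/\epsilon)^{O(1)}$ arcs, and their plans and circuits have size $N^{O(1)}$. All load functions are capped at $2^B-1$.

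### 5.1 The mixed-integer nonlinear set

Let $a\in\mathbb Z^n_+$ and $\mu\in\mathbb Z^n_{++}$. Let $f$ be monotone and nonconstant on $[0,a^\top\mu]$, with maximum $f^*$. Concavity is not needed. Let $\rho$ be the ratio of the largest to the smallest positive value of $f^*-f(a^\top x)$ over the integer points of the box. Let $N$ bound $\log_2\rho$ and the encoding length of $(a,\mu)$. If $f$ takes integer values at these points, then $\log_2\rho$ is at most their bit length plus one.

**Theorem 5.1.** *The set $\mathcal X$ has compact relaxations $Q$ with the following property. For every inequality $w\le\pi_0+\pi^\top x$ that is valid for $\mathcal X$, all points of $Q$ satisfy*

$$w\le\pi_0+\pi^\top x+\epsilon\max_{i\in[n]}\mu_i|\pi_i|.\tag{13}$$

*Proof.* Replacing $x$ by $\mu-x$ if necessary, we may assume that $f$ is nonincreasing. Put $g(z)=f(0)-f(z)$ and $\eta=\epsilon/(2n)$. Choose a set $\Gamma$, consisting of $0$ and a geometric progression of length $O(N/\eta)$, such that each value $g(a^\top x)$ has some $\gamma\in\Gamma$ with $g(a^\top x)\le\gamma\le(1+\eta)g(a^\top x)$.

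Split $\mu_i$ into the parts $1,2,\dots,2^{r-2},\ \mu_i-2^{r-1}+1$, where $r=\lceil\log_2(\mu_i+1)\rceil$. The subset sums of these parts are exactly $0,\dots,\mu_i$.

Build a chain that starts with load $0$ and has two parallel arcs for each part $p$ of each $\mu_i$. One arc *takes* the part and adds $pa_i$ to the load. The other *skips* it. End the chain with one arc into the root for each $\gamma\in\Gamma$. This arc returns $0$ if the incoming load $\ell$ satisfies $\ell\le a^\top\mu$ and $g(\ell)\le\gamma$, and returns $1$ otherwise. This is a comparison of $\ell$ with a constant. The budget is $0$.

Let $x(y)$ and $\gamma(y)$ be the linear maps that give the sums of the parts taken and the chosen element of $\Gamma$. Let $Q_0$ be a relaxation from Theorem 1.1 with accuracy $\eta$, and define

$$Q=\Big\{(w,x(y)):\ y\in Q_0,\ w\le f(0)-\frac{\gamma(y)}{1+\eta}\Big\}.$$

The choice of $\Gamma$ gives $\mathcal X\subseteq Q$.

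Take a valid inequality. Put $C=\sum_i\mu_i\max\{0,-\pi_i\}$, and let $M$ be the minimum of $g(a^\top x)+\pi^\top x+C$ over the integer points of the box. Then $0\le M\le C$, where the upper bound comes from $x=0$. Validity means that $\pi_0\ge f(0)+C-M$.

Charge $p\max\{0,\pi_i\}$ for taking a part $p$ of $\mu_i$, charge $p\max\{0,-\pi_i\}$ for skipping it, and charge $\gamma$ for the last arc. By (1), a point $y\in Q_0$ has cost $\gamma(y)+\pi^\top x(y)+C$, and $\pi^\top x(y)+C\ge0$. Every feasible plan costs at least $M$. Theorem 1.1(i) therefore gives

$$\frac{\gamma(y)}{1+\eta}+\pi^\top x(y)+C\ge\frac{1-\eta}{1+\eta}M\ge M-2\eta C.$$

Hence $w-\pi^\top x\le\pi_0+2\eta C$ on $Q$. Since $C\le n\max_i\mu_i|\pi_i|$, this proves (13). ∎

**Remark 5.2.** Inequality (13) covers all the lifted inequalities of [18] at once, together with every other facet involving $w$. For a concave $f$ that is not monotone, choose $\lambda$ so that $f(z)-\lambda z$ is monotone on $[0,a^\top\mu]$, and apply the theorem to this function and the variable $w-\lambda a^\top x$. The error becomes $\epsilon\max_i\mu_i|\pi_i-\lambda a_i|$. Proposition 5.5 shows that (13) itself cannot be kept for linear relaxations.

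### 5.2 Constrained paths, lot-sizing and fixed-charge flows

The following lemma transfers Theorem 1.1(i) to the natural variables of a model.

**Lemma 5.3.** *Let $\mathcal Y\subseteq\mathbb R^n_+$ be a set whose convex hull is a polytope. Let $\mathcal D$ be a monotone program and $\Psi$ a nonnegative matrix such that*

*(a) for every feasible plan $y$, some $x\in\mathcal Y$ satisfies $x\le\Psi y$;*

*(b) for every vertex $x$ of $\operatorname{conv}(\mathcal Y)$, some feasible plan $y$ satisfies $\Psi y\le(1+\eta)x$.*

*Let $Q_0$ be a relaxation from Theorem 1.1 with accuracy $\eta$. Then $Q=\{x:\Psi y\le(1+\eta)x\text{ for some }y\in Q_0\}$ contains $\mathcal Y$, and $c^\top x\ge(1-2\eta)\min\{c^\top x':x'\in\mathcal Y\}$ for all $x\in Q$ and $c\ge0$.*

*Proof.* The set $Q$ is convex, so (b) gives the inclusion. By (a), every feasible plan has $\Psi^\top c$-cost at least the minimum of $c$ over $\mathcal Y$. Apply Theorem 1.1(i) to $\Psi^\top c$ and divide by $1+\eta$. ∎

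We consider the following sets, with nonnegative integer data.

1. *Resource-constrained paths.* Each arc $e$ of a digraph has a nondecreasing function $\tau_e:\mathcal L\to\mathcal L$ with $\tau_e(\ell)\ge\ell$, given by a circuit. It maps the departure time to the arrival time. The set consists of the incidence vectors of the source–sink paths that start at time $0$ and arrive by time $b$. Additive resources and time windows with waiting are special cases.

2. *Capacitated lot-sizing.* The set consists of all $(x,s,z)\ge0$ with $s_0=s_n=0$ and
$$s_{t-1}+x_t=d_t+s_t,\qquad x_t\le C_tz_t,\qquad z_t\in\{0,1\}\qquad(t\in[n]).$$

3. *Fixed-charge flows.* In a two-terminal series-parallel digraph, the set consists of all $(x,z)$ such that $x$ is a source–sink flow of value $D$, with $0\le x_e\le C_ez_e$ and $z_e\in\{0,1\}$. A bundle of parallel arcs gives the single-node flow set.

**Theorem 5.4.** *Let $\mathcal Y$ be a nonempty set of one of these three kinds, with encoding length at most $N$. Then $\mathcal Y$ has compact relaxations on which every nonnegative cost vector has value at least $1-\epsilon$ times its minimum over $\mathcal Y$.*

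*Proof.* We verify the conditions of Lemma 5.3 with $\eta=\epsilon/2$.

*Paths.* Use a node $(v,j)$ for each vertex $v$ and each $j$ below the number of vertices. Start with load $0$ at (source, $0$). For each arc $e=uv$, join $(u,j)$ to $(v,j+1)$ with load function $\tau_e$. Join every copy of the sink to the root with the identity function, and use the budget $b$. Let $\Psi$ count the uses of each original arc.

Feasible plans are feasible walks, and they include all feasible paths. This gives (b). Deleting a closed subwalk cannot delay the arrival, which gives (a).

For the other two sets, let $D$ be the total demand. Let $\Gamma$ consist of $0$, $D$, and the numbers $\lfloor(1+\eta)^j\rfloor\le D$. Every integer in $[0,D]$ can be rounded up to $\Gamma$ at the cost of a factor at most $1+\eta$. An *allowance* for a capacity $C$ is a number $\min\{\gamma,C\}$ with $\gamma\in\Gamma$. The vertices of both hulls are integral, because fixing $z$ leaves a network flow polytope. Choose $B$ with $2^B-1>2D$, and use the budget $0$.

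*Lot-sizing.* Use the nodes $n,n-1,\dots,0$, starting with load $0$ at node $n$. For each allowance $\xi$ for $C_t$ and each $\sigma\in\Gamma$, join node $t$ to node $t-1$ with

$$\varphi(\ell)=\begin{cases}\max\{0,\ell+d_t-\xi\},&\ell\le\sigma,\\ 2^B-1,&\ell>\sigma.\end{cases}$$

The corresponding column of $\Psi$ has the entries $\xi$, $\sigma$ and $\mathbf 1\{\xi>0\}$ in the positions $x_t$, $s_t$ and $z_t$.

In a feasible plan the second case never occurs. Let $s_t$ be the load at node $t$, and put $x_t=\min\{\xi_t,s_t+d_t\}$ and $z_t=\mathbf 1\{\xi_t>0\}$. This point proves (a). For (b), round up the values $x_t$ and $s_t$ of a vertex to obtain $\xi_t$ and $\sigma_t$. By backward induction, the load at node $t$ is at most $s_t$, so the plan is feasible.

*Flows.* Use one node for each subnetwork in a binary series-parallel decomposition. Its load is the amount by which its maximum flow under the chosen allowances falls short of $D$.

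A single network arc $e$ has one tailless arc for each allowance $\xi$ for $C_e$, with load $D-\xi$. The column of $\Psi$ has the entries $\xi$ and $\mathbf 1\{\xi>0\}$ in the positions $x_e$ and $z_e$. Series composition has $\varphi=\max\{\ell_1,\ell_2\}$, and parallel composition has $\varphi=\max\{0,\ell_1+\ell_2-D\}$. Their columns of $\Psi$ are zero. A plan is feasible exactly when its allowances support a flow of value $D$. This gives (a), and rounding up the flow of a vertex gives (b). ∎

### 5.3 Necessity of the assumptions

We first consider two loads. For $T\subseteq[k]$, put

$$\lambda_T(x)=\sum_{i\in T}x_{ii}-2\sum_{i,j\in T,\ i<j}x_{ij}.$$

The inequalities $\lambda_T\le1$ are valid for the correlation polytope, which is the convex hull of the binary points with $x_{ij}=x_{ii}x_{jj}$. Braun, Fiorini, Pokutta and Steurer [6] prove that every polyhedron that contains this polytope and satisfies $\lambda_T\le2$ for all $T$ needs a linear formulation of size $2^{\Omega(k)}$. We combine this with the usual aggregation of equations, as in [22].

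**Proposition 5.5.** *For $n=k^2$, there is an $a\in\mathbb Z^n$ for which each of the following requires linear formulations of size $2^{\Omega(\sqrt n)}$:*

*(i) a relaxation of $\{x\in\{0,1\}^n:a^\top x=0\}$ within $\ell_1$-distance $1/2$ of its convex hull;*

*(ii) a relaxation of $\mathcal X$, with $f(z)=-|z|$ and binary $x$, that satisfies (13) with $\epsilon=1/2$.*

*Proof.* For binary variables, the equation $x_{ii}+x_{jj}-2x_{ij}-x'_{ij}=0$ can be satisfied by a choice of $x'_{ij}$ exactly when $x_{ij}=x_{ii}x_{jj}$. Let $a^\top x$ be the sum of these left-hand sides over $i<j$, weighted by distinct powers of $4$. Each left-hand side has absolute value at most $3$, so $a^\top x=0$ forces all of them to vanish. Hence the hull in (i) projects onto the correlation polytope.

The coefficients of $\lambda_T$ have absolute value at most $2$. A relaxation as in (i) therefore satisfies $\lambda_T\le2$, and the bound of [6] applies.

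For (ii), the inequality $w\le(1-\lambda_T(x))/k$ is valid for $\mathcal X$. Indeed, its right-hand side is nonnegative if $a^\top x=0$, and otherwise it is at least $-1\ge-|a^\top x|$. By (13), the section $w=0$ of the relaxation satisfies $\lambda_T\le2$, and the same bound applies. ∎

After complementing variables, the set in (i) is described by two knapsack constraints. Thus the linear statement of Theorem 1.1 fails for two loads.

Next, we consider the circuits. Hrubeš and Talebanfard [14] show that there is a set $A\subseteq\{0,1\}^n$ such that every polytope whose binary points are exactly $A$ needs a linear formulation of size $2^{\Omega(n)}$.

**Proposition 5.6.** *If the circuit sizes are unrestricted, then there are monotone programs with $|V|,|E|,B=O(n)$ and $d_e\le1$ for which Theorem 1.1(ii), with $\epsilon=1/2$, requires linear formulations of size $2^{\Omega(n)}$.*

*Proof.* Let $\beta(x)=\sum_i2^{i-1}x_i$. Build a chain that first chooses $x\in\{0,1\}^n$ and accumulates the load $\beta(x)$. It then applies the nondecreasing map $\ell\mapsto\ell+\mathbf 1\{\ell\notin\beta(A)\}$. Finally, it chooses $x'\in\{0,1\}^n$ and adds $\sum_i2^{i-1}(1-x'_i)$. With budget $2^n-1$, the choice $(x,x)$ is feasible exactly when $x\in A$.

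A binary point has $\ell_1$-distance at least $1$ from the hull of the other binary points. Project the relaxation onto $(x,x')$ and impose $x=x'$. The result is a polytope whose binary points are exactly $A$. ∎

## 6 Conclusion

We have shown that every monotone program has a semidefinite relaxation scheme of fully polynomial size and a linear one of quasi-polynomial size. The relaxations are explicit and independent of the objective, so they can be inserted into any larger model that contains one of these sets. For $\mathcal X$ with $f$ monotone, they approximately imply all valid inequalities without any separation procedure.

Two limitations remain. The exponents are large, and we make no claim about computational performance. We also do not obtain linear formulations of polynomial size for general monotone programs. By Section 4, a linear $\delta$-test of size $(m/\delta)^{O(1)}$ would be enough to obtain them.
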